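# Exact flip rates in the dynamic finite-size scaling of the two-dimensional Ising model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the relaxational dynamics of the two-dimensional Ising model on a periodic lattice, at any $T<T_c$, in fields weak enough that both phases coexist. The dynamic finite-size scaling theory of Pelissetto and Vicari describes this regime by a two-state process, whose rate is an undetermined function of the field. We prove the two-state description and determine this function for any superposition of a smooth field, line fields and single-site fields. The rates are governed by the conductance of a two-dimensional medium, whose points are the positions of two interfaces. We obtain closed formulas for uniform, site and line fields, the last two by checkerboard duality. We also prove that, at fixed equilibrium magnetization, no field gives slower flips than the uniform one.

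## I. Introduction

A finite system at a first-order transition does not select a phase. When the field is of the order of the inverse volume, both phases have finite weight, and static quantities obey known finite-size scaling laws [1,2]. A local dynamics tunnels between the phases on a time scale that is exponentially large in the linear size $L$.

Pelissetto and Vicari [3] formulated a dynamic finite-size scaling (DFSS) theory for this regime. They argued that the magnetization follows a two-state Markov process with rates $I_\pm$, and tested this picture by simulations. The statics fixes $I_+/I_-$. The dependence of $I_+$ itself on the field remained an unknown function, which had to be measured for each geometry of the field. Later studies extended the framework to other boundary conditions and to slowly varying fields [4–6], without determining this function.

More is known in zero field. Brendel, Barkema and van Beijeren [7] described a flip as the creation of a strip followed by the diffusion of its width, within a one-dimensional approximation. Kim and Seo [8] made a similar picture rigorous for $T\to0$. At fixed $T<T_c$, the exponential growth rate of the tunneling time is known for free boundary conditions [9], and relaxation within one phase is known to be much faster [10–12]. These results do not resolve the factors of order one by which a field changes the rates.

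In this paper we compute these factors exactly for the two-dimensional Ising model, at every $T<T_c$. The main point is that the width of the strip is not a sufficient reaction coordinate. An inhomogeneous field is sensitive to the positions of both interfaces, and the rate solves a conduction problem in these two variables. The derivation is rigorous and does not assume an effective interface model.

Section II gives the definitions. Section III states the general result, and Sec. IV applies it to the three geometries of Ref. [3]. Sections V and VI contain the proof, and Sec. VII our conclusions. Three technical estimates are derived in the Appendices.

## II. Definitions

### A. The model

On the periodic $L\times L$ square lattice we consider
$$\mathcal H=-\sum_{\langle ij\rangle}s_is_j-\sum_i h_is_i ,\qquad s_i=\pm1,$$
at fixed $\beta>\beta_c$. The spontaneous magnetization is $m_0=[1-\sinh^{-4}2\beta]^{1/8}$. The interface tension, in units of $T$, is $\kappa=2\beta+\ln\tanh\beta$.

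The field is a sum of three terms, whose parameters do not depend on $L$:

- a profile $r(i/L)/L^2$, with $r$ continuous on the unit torus;
- fields $u_k/L$ on finitely many rows or columns, at fixed rescaled positions;
- fields $g_k$ on finitely many sites, at fixed distinct rescaled positions $x_k$.

Let $l_k$ be the length measure on the $k$th line. We encode the field in a signed measure on the unit torus,
$$\nu=\beta m_0\Big[r(x)\,d^2x+\sum_k u_k l_k\Big]+\sum_k \operatorname{artanh}(m_0\tanh\beta g_k)\,\delta_{x_k}.\tag{1}$$
Its total mass is denoted by $X$, and its projections on the two axes by $\nu_1,\nu_2$.

### B. The dynamics

Time is continuous, and spin $i$ flips at rate
$$W_i^h=W\Big(s_i\big[h_i+\textstyle\sum_{j\sim i}s_j\big]\Big).$$
The function $W$ is positive, continuous and nonincreasing, and $W(y)=e^{-2\beta y}W(-y)$. This includes the Metropolis and heat-bath rules with random updates.

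We denote the spectral gap by $\lambda_h$, and its zero-field value by $\lambda_0$. The dynamics starts from the all-minus configuration. We monitor $M=L^{-2}\sum_is_i$ and $m_r(t)=\langle M(t)\rangle/m_0$.

## III. Dynamic scaling behavior in the coexistence region

### A. General result

A strip of plus phase between the rescaled heights $a$ and $b$ is a point of
$$\Omega=\{(a,b):0<b-a<1\},\qquad (a,b)\equiv(a+1,b+1).$$
The boundaries $b-a=0$ and $b-a=1$ represent the minus and plus phases. For $j=1,2$ define
$$w_j(a,b)=e^{V(b)-V(a)-X},\qquad V(b)-V(a)=2\nu_j\big((a,b]\big),\tag{2}$$
where $\nu_j$ is extended periodically. This will turn out to be the factor by which the field reweights the strip. Regarding $w_j$ as a conductivity, we set
$$\Sigma_j=\min_F\frac12\int_\Omega w_j\,|\nabla F|^2\,da\,db,\qquad \Sigma=\frac{\Sigma_1+\Sigma_2}{2}.\tag{3}$$
The minimum is over $F\in H^1(\Omega)$ with $F=0$ at $b-a=0$ and $F=1$ at $b-a=1$. In zero field $\Sigma=1$.

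**Theorem.** *For every $T<T_c$ and every field of Sec. II A,*
$$\lim_{L\to\infty}\lambda_h/\lambda_0=\Sigma\cosh X .\tag{4}$$
*Let $I_0=\lambda_0/2$ and $\theta=I_0t$. For $\theta>0$, the finite-dimensional distributions of $M/m_0$ converge to those of a two-state Markov process started at $-1$. Its flip rates into $\pm1$ are*
$$I_\pm/I_0=\Sigma\,e^{\pm X}.\tag{5}$$

In particular,
$$m_r\to\tanh X-(1+\tanh X)\exp(-2\theta\,\Sigma\cosh X).\tag{6}$$
Once time is measured in units of the zero-field flip time, no free function or parameter is left. The result is the same for all update rules $W$.

### B. No field is slower than the uniform one

**Proposition.** *For every field, $\Sigma\ge X/\sinh X$. Equality holds if and only if both $\nu_1$ and $\nu_2$ are uniform.*

*Proof.* Fix $j$ and put
$$U_-(b)=\int_{b-1}^be^{V},\qquad U_+(a)=\int_a^{a+1}e^{-V}.$$
Since $V(y+1)=V(y)+2X$, we have
$$U_\mp'=\pm(1-e^{-2X})e^{\pm V},\qquad U_\mp(1)=e^{\pm2X}U_\mp(0).$$
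At fixed $b$, the function $F$ goes from 1 to 0 as $a$ goes from $b-1$ to $b$. The Cauchy–Schwarz inequality therefore gives
$$\int_\Omega w(\partial_aF)^2\ge\int_0^1\frac{e^{V(b)-X}}{U_-(b)}\,db=\frac{[\ln U_-]_0^1}{2\sinh X}=\frac X{\sinh X}.$$
For $X=0$ the middle integral is directly seen to be 1. The same bound holds for $\partial_bF$, with $U_+$ in place of $U_-$.

Equality in both bounds requires
$$F=\frac{\int_a^be^V}{U_-(b)}=\frac{\int_a^be^{-V}}{U_+(a)}.$$
Letting $b\to a$ gives $e^{2V}=U_-/U_+$ almost everywhere. It follows that $(U_-U_+)'=0$, so $e^V$ is proportional to $U_-$. Then $U_-'$ is proportional to $U_-$, and $V$ is linear. Conversely, for linear $V$ the two expressions for $F$ coincide, and the bound is attained. ∎

The equilibrium magnetization $m_0\tanh X$ depends only on $X$. Thus, at a given magnetization, any field with a nonuniform projection makes both rates strictly larger. This holds even for fields of mixed sign with $X=0$.

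## IV. Uniform fields and fields on small domains

We write $\tau_f=1/I_+$ for the mean waiting time of the limit process.

### A. Uniform field

For $h=r_1/L^2$ we have $X=\beta m_0r_1$ and $\Sigma=X/\sinh X$. Hence
$$\frac{\tau_f(r_1)}{\tau_f(0)}=\frac{1-e^{-2X}}{2X},\qquad \frac{\lambda_h}{\lambda_0}\to X\coth X .\tag{7}$$
The first expression is the scaling function $f_T(r_1)/f_T(0)$ left open in Ref. [3]. It is also what the approximation of Ref. [7] suggests if one adds a linear potential.

### B. Field on a site

Here $\tanh X=m_0\tanh\beta g$, and each projection is a point mass, which we place at the origin. The conductivity is $e^X$ if $(a,b]$ contains an integer, and $e^{-X}$ otherwise.

Reflect $\Omega$ repeatedly across its boundaries. The plane is then covered by a checkerboard of unit squares with conductivities $e^{\pm X}$. By the theorem of Keller and Dykhne [13], the effective conductivity of a checkerboard is isotropic and equals the geometric mean of the two values, which is 1.

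Consider the potential on this checkerboard with mean gradient $(-1,1)$. By uniqueness and reflection symmetry it is constant on each line $b-a\in\mathbb Z$, and it increases by 1 from one such line to the next. It is therefore the minimizer in Eq. (3), and $\Sigma=1$. We obtain
$$\frac{I_\pm}{I_0}=\left(\frac{1+m_0\tanh\beta g}{1-m_0\tanh\beta g}\right)^{\pm1/2},\qquad \frac{\lambda_h}{\lambda_0}\to\frac1{\sqrt{1-m_0^2\tanh^2\beta g}} .\tag{8}$$

### C. Field on a line

For a field $u/L$ on one line, $X=\beta m_0u$. One projection is a point mass and the other is uniform, so
$$\frac{I_\pm}{I_0}=\frac{e^{\pm X}}2\left(1+\frac X{\sinh X}\right).\tag{9}$$
Comparing with the uniform field $r_1=u$, we find
$$\frac{\tau_f^{\rm line}}{\tau_f^{\rm uniform}}=\frac{2X}{X+\sinh X}.\tag{10}$$
Reference [3] observed that the line field gives faster flips, and fitted this ratio to $L^{-0.75(10)}$. The theorem confirms the acceleration. It also shows that, for the dynamics of Sec. II B, the ratio has a positive limit, so such a power law cannot be asymptotic.

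### D. Comparison with published data

The table compares our limits with the flip-time ratios measured in Ref. [3] at $T=0.9T_c$, where $\beta m_0=0.4387$.

| Field | Uniform reference | $L\to\infty$ | Data of Ref. [3] |
|---|---|---|---|
| site, $g=1$ | $r_1=1$ | 0.975 | 0.91–0.93 ($16\le L\le24$) |
| site, $g\to\infty$ | $r_1=1$ | 0.352 | 0.174–0.176 ($16\le L\le28$) |
| line, $u=1$ | $r_1=1$ | 0.984 | 0.96–0.98 ($20\le L\le24$) |
| line, $u=10$ | $r_1=10$ | 0.197 | 0.11–0.14 ($24\le L\le32$) |

The weak-field entries are close, while the strong-field entries differ by up to a factor of two. Those simulations used small lattices and a checkerboard update, so they do not test the limit directly.

There is a heuristic reason to expect slow convergence. Near a corner of the checkerboard the potential scales with an exponent $\gamma$ given by $\tan(\pi\gamma/4)=e^{-|X|}$. Cutting off this singularity at the relative interface width $L^{-1/2}$ suggests corrections of order $L^{-\gamma}$. In the two discrepant cases $\gamma\approx0.29$ and $\gamma\approx0.016$.

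## V. Strips and their interfaces

### A. Conventions

A quantity is *negligible* if it is $O(e^{-(\ln L)^n})$ for every $n$. It is *moderate* if it is $O(e^{(\ln L)^n})$ for some $n$. The symbol $\simeq$ means equality up to a negligible error. We use the scales
$$R=\lfloor L^{3/4}\rfloor,\quad t_0=L^{1/2},\quad t_1=e^{(\ln L)^5},\quad t_2=e^{(\ln L)^6}.$$

Let $\mu$, $W_i$, $\mathcal L$ and $P_t$ be the zero-field Gibbs measure, rates, generator and semigroup. Let $s^i$ be $s$ with spin $i$ reversed, and put
$$\nabla_if=f(s^i)-f(s),\qquad \mathcal D_f=\tfrac12\sum_iW_i(\nabla_if)^2,\qquad\mathcal E(f)=\mu(\mathcal D_f).$$
The field multiplies $\mu$ by
$$\rho=e^{\beta\sum_ih_is_i}\prod_k(\cosh^2\beta g_k-m_0^2\sinh^2\beta g_k)^{-1/2}.$$
With $\mathcal E_h(f)=\frac12\sum_i\mu[\rho W_i^h(\nabla_if)^2]$, the gap is
$$\lambda_h=\min_f\frac{\mathcal E_h(f)}{\mu(\rho)\operatorname{Var}_hf}.\tag{11}$$
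Since $\sum_i|h_i|$ is bounded, the forms $\mathcal E_h$ and $\mathcal E$ are comparable up to constants.

All trajectories are driven by the same Poisson clocks, with separate clocks for raising and lowering attempts [14]. This coupling preserves the order of configurations, and simultaneous flips have the same direction. Information travels a distance $\ell\ge Ct$ in time $t$ with probability at most $Ce^{-\ell}$.

Let $\Lambda_i$ be the square of radius $R$ around $i$. Run the dynamics in $\Lambda_i$ for a time $t_0$ twice: from $s$ with the exterior frozen to minus, and from all plus with the exterior frozen to plus. We call $s$ *$+$settled at $i$* if the two final values of spin $i$ agree with probability at least $1-\epsilon_L$, both with and without the field. Here $\epsilon_L$ is a negligible number fixed in App. B. The property is increasing in $s$. We define *$-$settled* in the same way.

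Appendix B shows that, in the infinite-volume plus phase, a site fails to be $+$settled with negligible probability. In particular, the all-plus configuration remains $+$settled after any one spin is reversed. The definition and the finite speed of propagation give the following fact.

**Order property.** *Suppose that at each site $i$ either $s$ is $-$settled, or $s'$ is $+$settled, or $s\le s'$ on $\Lambda_i$. Then $s(t_0)\le s'(t_0)$ on any moderate set of sites, except with negligible probability.*

### B. Equilibrium

We use Peierls contours, with a fixed rule for rounding corners. A contour is *small* if its diameter is at most $L^{1/5}$. It is *horizontal* if it winds once horizontally and not vertically. A horizontal contour is *regular* if its vertical extent is at most $L^{2/3}$. Its *height* is the row just below its lowest point.

A configuration is *pure* if all its contours are small and all sites are settled with the same sign. It is a *strip at $(a,b)$* if:

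- all contours are small, except two regular horizontal ones at heights $La$ and $Lb$, with the plus phase between them;
- every site at vertical distance at least $2R$ from both heights is settled with the sign of its phase.

Vertical strips are defined likewise, and we mostly suppress the orientation. Let $\pi_{a,b}$ be $\mu$ conditioned on a strip at $(a,b)$.

**Lemma 1.** *There is a number $Z=e^{-2\kappa L+O(\ln L)}$ with the following properties. Fix $\epsilon>0$. Statements about laws hold up to negligible errors.*

*(a) Pure configurations have probability $1-o(1)$. They are locally distributed as the infinite-volume phases, and regions at distance $R$ are independent.*

*(b) For $\epsilon\le b-a\le1-\epsilon$, strips at $(a,b)$ have probability $Z/L^2$, with negligible relative error. Under $\pi_{a,b}$ four regions are independent: the two bands within $6R$ of the heights $La$ and $Lb$, and the two regions farther than $7R$ from both. The law of each band depends on $(a,b)$ only through a translation. The other two regions are distributed as in the pure phases.*

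*(c) Consider configurations that contain two horizontal contours with points at vertical distance at least $\epsilon L$, but are not strips. Their probability is negligible compared with $Z$.*

*(d) There is a function $\chi\in\{0,1\}$ that vanishes on pure minus configurations and on strips with $b-a<0.4$, and equals 1 on pure plus configurations and on strips with $b-a>0.6$. Apart from a set of probability negligible compared with $Z$, a flip can change $\chi$ only at strips with $0.4\le b-a\le0.6$.*

The proof is in App. A.

Modifying a strip inside a box of side $o(L)$ leaves a winding contour near each interface. A single flip changes $\mu$ by a bounded factor. By (c), strips that have a non-strip neighbor therefore form a negligible fraction. We call them *exceptional*.

Lemma 1 also fixes the weights. In a pure phase or a strip, the profile and line terms of $\sum_ih_is_i$ have vanishing variance. Each site field contributes an independent factor with mean $e^{\pm\nu(\{x_k\})}$. Thus
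$$\mu(\rho\mid\text{pure }\pm)\to e^{\pm X},\qquad \pi_{a,b}(\rho)\to w(a,b).\tag{12}$$
The second limit is uniform when the interfaces stay at a macroscopic distance from the *defect rows*, namely those that carry a horizontal line field or a site field.

### C. Interface coordinates

We need a crude bound showing that an interface does move. Let $\mathcal E'$ be the part of $\mathcal E$ that comes from flips between strips with positions within $o(1)$ of $(a,b)$.

**Lemma 2.** *For $\epsilon\le b-a\le1-\epsilon$ and $f$ bounded uniformly in $L$,*
$$|\pi_{a,b+1/L}(f)-\pi_{a,b}(f)|\le e^{C(\ln L)^4}\sqrt{\mathcal E'(f)/Z}+L^{-5}.$$

The proof is in App. C.

We now correct the positions so that they have almost no drift. This is the idea of harmonic coordinates [15]. Here monotonicity keeps the correction small, so we never need the actual mobility of the interface.

**Lemma 3.** *There are functions $A,B$ on strips, and a number $D$ with $e^{-C(\ln L)^4}\le D\le CL^2$, such that for $\epsilon\le b-a\le1-\epsilon$ and nonexceptional strips:*

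*(i) $A=a+o(1)$ and $B=b+o(1)$, so $\nabla_iA$ and $\nabla_iB$ are $o(1)$.*

*(ii) $\mathcal LA$ and $\mathcal LB$ are $O(1/t_2)=o(D)$.*

*(iii) Up to negligible errors, $B$ is increasing in each spin, and $\nabla_iB$ vanishes unless $i$ is within $5R$ of height $Lb$ and depends only on the spins within $6R$ of that height. The same holds for $-A$ at height $La$.*

*(iv) $\pi_{a,b}(\mathcal D_A)\simeq\pi_{a,b}(\mathcal D_B)\simeq D$.*

*Proof.* Consider the zero-field dynamics on the infinite cylinder of circumference $L$. Let $\eta_k$ be plus on the rows $i_2\le k$ and minus above. Let $\mathcal M$ be the sum of the spins in the rows $-N<i_2\le N$, with $N=\lceil t_2^2\rceil$. Let $m(t)$ be the mean spin at time $t$, starting from all plus.

For $t\le2t_2$ we have $m(t)\ge m_0/2$. Indeed, freezing the rows $|i_2|\ge N$ to plus has a negligible effect at the origin. The process then dominates the equilibrium one, whose magnetization is $m_0+o(1)$ by fact (F1) of App. A.

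Define the increasing function
$$H=\frac{\int_{t_2}^{2t_2}P_t\mathcal M\,dt}{2L^2\int_{t_2}^{2t_2}m(t)\,dt}.$$
Suppose $\eta_{-L}\le s\le\eta_L$. Shifting $s$ up by one row amounts to adding a row at the bottom of the window and removing one at the top. These rows are too far away to feel the interface. The shift therefore raises $P_t\mathcal M$ by $2Lm(t)$, and $H$ by $1/L$, up to negligible errors.

By symmetry $P_t\mathcal M(\eta_0)=0$. Hence $H(\eta_k)\simeq k/L$ for $|k|\le L$, and monotonicity gives $|P_t\mathcal M(s)|\le CL^2$. Since $\mathcal LP_t=\partial_tP_t$, we obtain
$$|\mathcal LH(s)|\le C/t_2 .$$

Next, $H$ is $P_{t_0}$ applied to an increasing function of moderate size. The order property then gives $H(s)\simeq H(s')$ whenever $s$ and $s'$ coincide for $|i_2|\le5R$, and both are $+$settled for $i_2\le-3R$ and $-$settled for $i_2\ge3R$.

Given a strip, translate the height $Lb$ to zero and keep the rows $|i_2|\le6R$. Continue with plus below and minus above, and call the result $\tilde s$. Set
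$$B(s)=b+H(\tilde s).$$
Define $A$ in the same way at the lower interface, with all spins reversed. Property (i) follows from $\eta_{-7R}\le\tilde s\le\eta_{7R}$.

If $s$ is nonexceptional, then $\tilde s$ and every $\tilde s^i$ are settled for $|i_2|\ge3R$, because being settled is a monotone property. Thus $\nabla_iB(s)\simeq\nabla_iH(\tilde s)$ for $|i_2|\le5R$, even when the flip changes $b$. For the other sites both sides are negligible. The sites with $|i_2|>2N$ give a negligible total contribution to $\mathcal LH$. This proves (ii) and (iii). Lemma 1(b) and spin-flip symmetry give (iv), and (i) gives the upper bound on $D$.

Finally, $\pi_{a,b+1/L}(B)-\pi_{a,b}(B)\simeq1/L$, while $\mathcal E'(B)/Z$ is at most $D$ up to a negligible term. Lemma 2 yields the lower bound on $D$. ∎

All negligible errors are therefore $o(D)$. If $\rho'$ is a bounded function of the spins farther than $7R$ from both interfaces, Lemmas 1(b) and 3 give
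$$\pi_{a,b}(\rho'\mathcal D_B)=D\,[\pi_{a,b}(\rho')+o(1)],\tag{13}$$
and the same holds for $A$.

## VI. Derivation of the flip rates

By Eq. (12), $\mu(\rho)\to\cosh X$, and the two phases have limiting probabilities $p_\pm=e^{\pm X}/(2\cosh X)$. Suppose that a bounded function $f$ tends to 0 on pure minus and to 1 on pure plus configurations. Then
$$\mu(\rho)\operatorname{Var}_hf\to\frac1{4\cosh X}.\tag{14}$$
We shall prove that
$$\lambda_h=16DZ\,[\Sigma\cosh X+o(1)],\tag{15}$$
which implies Eq. (4).

### A. Upper bound

For each orientation choose a smooth $F_j$ that equals 0 for $b-a\le\epsilon$ and 1 for $b-a\ge1-\epsilon$. Put $f=F_j(A,B)$ on strips with $\epsilon/2\le b-a\le1-\epsilon/2$, and $f=\chi$ elsewhere.

By Lemma 1(c,d), only flips between strips contribute to the energy at order $DZ$. For these flips,
$$\nabla_if=[\partial_aF_j+o(1)]\nabla_iA+[\partial_bF_j+o(1)]\nabla_iB,$$
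and $\nabla_iA\,\nabla_iB$ is negligible.

If the interfaces are at least $\delta L$ from the defect rows, the field within $7R$ of them changes $\rho$ and the rates by factors $1+o(1)$. Equations (12) and (13) then apply. The remaining positions fill an area $O(\delta)$, and there we use $\rho W_i^h\le CW_i$. Letting $\delta\to0$ we find
$$\frac{\mathcal E_h(f)}{DZ}\to\sum_j\int_\Omega w_j|\nabla F_j|^2 .\tag{16}$$
Such functions $F_j$ are dense among those allowed in Eq. (3). Equations (11) and (14) now give the upper bound in Eq. (15). In particular, $\lambda_h$ is exponentially small.

### B. Lower bound in the interior

The gap has an increasing eigenfunction [16]. Indeed, increasing functions span all functions. If $f$ is increasing and has zero mean, the limit of $e^{\lambda_ht}P_t^hf$ is again increasing, and it is the projection of $f$ on the eigenspace of the gap.

Let $\phi$ be an affine image of such an eigenfunction, equal to 0 at all minus and to 1 at all plus. Then $0\le\phi\le1$ and $\mathcal E(\phi)\le CDZ$.

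Since $P^h_{t_0}\phi\simeq\phi$, the order property applies to $\phi$. It gives $\phi\simeq0$ on pure minus and $\phi\simeq1$ on pure plus configurations, so Eq. (14) holds for $\phi$.

Let $\Phi_L(a,b)$ be the value of $\phi$ on the configuration that is plus exactly between the heights $La$ and $Lb$. For any strip $s$ at $(a,b)$, the order property gives, with $\delta_L=4R/L$,
$$\Phi_L(a+\delta_L,b-\delta_L)-o(1)\le\phi(s)\le\Phi_L(a-\delta_L,b+\delta_L)+o(1).\tag{17}$$
The functions $\Phi_L$ are bounded and monotone in each variable. Along a subsequence, both bounds therefore converge in $L^1_{\rm loc}(\Omega)$ to the same function $\Phi$. It suffices to prove Eq. (15) along such subsequences.

Let $J=(J_a,J_b)$ be a smooth vector field with compact support in $\Omega$. For flips between strips define
$$\xi_i=\bar J_a\nabla_iA+\bar J_b\nabla_iB,$$
where the bar denotes the average of $J(A,B)$ over $s$ and $s^i$. For all other flips set $\xi_i=0$. Then $\xi_i(s^i)=-\xi_i(s)$. On nonexceptional strips, Lemma 3 gives
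$$\sum_iW_i\xi_i=[\partial_aJ_a+o(1)]\mathcal D_A+[\partial_bJ_b+o(1)]\mathcal D_B+o(D).$$
Detailed balance, together with Eq. (17), yields
$$\frac1{2DZ}\sum_i\mu[W_i\xi_i\nabla_i\phi]=-\frac1{DZ}\,\mu\Big[\phi\sum_iW_i\xi_i\Big]\to-\int\Phi\,\nabla\!\cdot\!J,\tag{18}$$
and also
$$\frac1{2DZ}\sum_i\mu[W_i\xi_i^2]\to\int|J|^2 .\tag{19}$$
Now use $(\nabla_i\phi)^2\ge2\xi_i\nabla_i\phi-\xi_i^2$ and optimize over $J$. Since $\mathcal E(\phi)\le CDZ$, it follows that $\Phi\in H^1(\Omega)$.

To include the field, take $J$ supported in a square $\mathcal C\subset\Omega$ of side $\delta$, whose closure avoids the defect rows. The interfaces then lie in two fixed bands of height $\delta L$. Set $\xi_i=0$ outside these bands, which is a negligible change. Let $\rho'$ be the factor of $\rho$ that comes from the sites outside the bands.

The total field in the bands is $O(\delta)$, so there $\rho W_i^h\ge(1-C\delta)\rho'W_i$. The relevant flips do not change $\rho'$. Hence Eqs. (18) and (19) remain valid with $\rho'$ inserted. By Eqs. (12) and (13), their limits are multiplied by a constant that equals $w\,[1+O(\delta)]$ throughout $\mathcal C$.

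We optimize over $J$, add disjoint squares, and let the squares shrink and exhaust $\Omega$ up to a null set. Including both orientations,
$$\liminf\frac{\mathcal E_h(\phi)}{DZ}\ge\sum_j\int_\Omega w_j|\nabla\Phi_j|^2 .\tag{20}$$
It remains to show that $\Phi_j$ has the boundary values required in Eq. (3). Physically, this says that creating a thin strip adds no resistance at leading order.

### C. Thin strips in zero field

Let $h=0$. Averaging $\phi$ over translations, we may take $\Phi_L$ and $\Phi$ to depend only on $v=b-a$. We set $\Phi_L(v)=0$ for $v\le0$. We show that $p=\Phi(0^+)$ vanishes.

Fix a small $\epsilon$. For $k=0,1,2$ modulo 3, start a process $\zeta_k$ from $\pi_{a,b}$, with $a=k/3-\epsilon$ and $b=(k+1)/3+\epsilon$ to lattice accuracy. All three processes use the same clocks. By Lemma 1(b), we may take the initial configurations equal to one common pure plus configuration in their plus regions, farther than $7R$ from their interfaces.

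Let $S$ be the first time at which one of the six interface positions has moved by $1/20$. We also stop at time $t_1$, or on reaching an exceptional strip. These two alternatives have probability $o(1)$:

- Each initial law is at most $CL^2\mu/Z$. By stationarity, the probability of reaching an exceptional strip before $t_1$ is negligible.
- Let $f(s)$ be the probability of remaining for a time $t_1$ among the strips whose positions are within $1/20$ of the initial one. The spectral theorem for the killed process gives $\mathcal E(f)\le CZ/t_1$. After $O(L)$ applications of Lemma 2 we reach a position where $f=0$. Hence $\pi_{a,b}(f)\to0$.

Since $t_1/t_2\to0$, the six coordinates are martingales up to time $S$, apart from a total drift $o(1)$. Consider the overlaps
$$Y_k=B(\zeta_{k-1})-A(\zeta_k),\qquad Y_k(0)=2\epsilon+o(1).$$
By Lemma 3(iii), simultaneous jumps of $B(\zeta_{k-1})$ and $-A(\zeta_k)$ have the same sign, up to negligible errors. The quadratic variation of $Y_k$ is thus at least the sum of the two separate ones. One of the six coordinates has moved by $1/20-o(1)$ at time $S$, so
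$$\sum_k\big\langle[Y_k(S)-Y_k(0)]^2\big\rangle\ge\frac1{400}-o(1).$$
These increments are bounded and have mean $o(1)$. Therefore, for some $k$, the increment is below $-c_0$ with probability at least $c_0$, where $c_0>0$ does not depend on $\epsilon$.

Take $4\epsilon<c_0$. Let $S'$ be the earlier of $S$ and the first time at which $Y_k\le-\epsilon$. Then $Y=Y_k(S')$ satisfies
$$Y\ge-\epsilon-o(1),\qquad\langle Y\rangle=2\epsilon+o(1),\qquad \Pr(Y\le-\epsilon)\ge c_0 .$$
Markov's inequality gives $\Pr(Y>\sqrt\epsilon)\le3\sqrt\epsilon+o(1)$.

Let $\zeta=\min(\zeta_{k-1},\zeta_k)$. A process started from $\zeta(0)$ stays below $\zeta$. Along that process, $\phi$ is a martingale up to a drift of order $\lambda_0t_1\to0$. Hence
$$\langle\phi(\zeta(0))\rangle\le\langle\phi(\zeta(S'))\rangle+o(1).$$

Initially $\zeta$ is $+$settled on a band of rescaled width $2\epsilon-o(1)$. At time $S'$ it is $-$settled outside a band of width $Y+o(1)$, and everywhere if $Y\le-\epsilon/2$. The order property then gives
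$$\phi(\zeta(0))\ge\Phi_L(\epsilon)-o(1),\qquad\phi(\zeta(S'))\le\Phi_L(Y+\epsilon/2)+o(1).$$
Combining these estimates and letting $L\to\infty$,
$$p\le(1-c_0)\,\Phi(2\sqrt\epsilon)+3\sqrt\epsilon .$$
As $\epsilon\to0$ this forces $p=0$.

The same argument applies to $1-\phi(-s)$ and to vertical strips. Thus the boundary values are 0 and 1, and Eq. (20) proves
$$\lambda_0=16DZ\,[1+o(1)].\tag{21}$$

### D. Thin strips in a field

We return to the function $\phi$ for a general field. Let $f$ be the test function of Sec. VI A with $F_j=\psi(b-a)$ and $0\le\psi'\le1+3\epsilon$. Its zero-field energy is $DZ[4+O(\epsilon)+o(1)]$.

For any fixed real $z$, the function $f+z(\phi-f)$ has zero-field variance tending to $1/4$. By Eq. (21), its zero-field energy is at least $DZ[4-o(1)]$. Choose $z=\pm\sqrt\epsilon$ and use $\mathcal E(\phi-f)\le CDZ$. For the bilinear form associated with $\mathcal E$ this gives
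$$\mathcal E(f,\phi)=DZ\,[4+O(\sqrt\epsilon)+o(1)].$$

We can also evaluate the left side from Eq. (18) with $J=\nabla F_j$, because $\nabla_if-\xi_i$ has energy $o(DZ)$. With $\bar\Phi_j(v)=\int_0^1\Phi_j(a,a+v)\,da$, the result is
$$\frac{\mathcal E(f,\phi)}{DZ}\to2\sum_j\int_0^1\psi'\,\bar\Phi_j'\,dv .$$
Letting $\epsilon\to0$, we obtain
$$\sum_j[\bar\Phi_j(1)-\bar\Phi_j(0)]=2 .$$
Since $0\le\Phi_j\le1$, each $\Phi_j$ has boundary values 0 and 1. The right side of Eq. (20) is then at least $4\Sigma$. This completes the proof of Eq. (15).

### E. Coarse-grained flip dynamics

By the order property, after time $t_0$ the process started from all minus coincides, with probability $1-o(1)$, with a process started from equilibrium conditioned to be pure minus. The law of the latter is at all times at most $C\mu$.

At any finite set of times the configurations are therefore pure, with probability $1-o(1)$. By Lemma 1(a), $M/m_0=2\phi-1+o(1)$ in probability at those times.

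Let $\bar\phi$ be the equilibrium mean of $\phi$, so that $\bar\phi\to p_+$. The eigenvalue equation reads
$$\big\langle\phi(s(t+t'))\,\big|\,s(t)\big\rangle=\bar\phi+[\phi(s(t))-\bar\phi]\,e^{-\lambda_ht'} .$$
Together with the Markov property, this identifies the limit as the two-state process with rates $I_\pm=\lambda_hp_\pm$. Equation (5) follows from Eq. (4), and the theorem is proved. ∎

## VII. Conclusions

We have proved the two-state DFSS description of the two-dimensional Ising model at all $T<T_c$, and determined the field dependence of its rates. The field enters through its total effective strength $X$, which fixes the statics, and through the conductance $\Sigma$, which is a property of the dynamics. For the geometries of Ref. [3], the scaling functions are given in closed form by Eqs. (6)–(9). For every field, $\Sigma\ge X/\sinh X$.

All rates are expressed in units of the zero-field rate. For the latter, our estimates give $\lambda_0=\exp[-2\kappa L+O(\ln^4L)]$, and they do not fix the power-law prefactor. We have not treated sequential updates or the Potts transition, and we have not proved a rate of convergence in $L$.

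## Appendix A: Equilibrium estimates

Let $\mathsf P_G$ be the law on even subgraphs $\omega$ of a dual graph $G$, with weight $e^{-2\beta|\omega|}$. Under $\mu$, the contours have this law conditioned on trivial homology modulo 2, and the global sign is uniform.

A compatible family $\Gamma$ of contours occurs when its own edges are present and certain adjacent edges are absent. Let $\Delta$ be the union of these two edge sets. The probability of $\Gamma$ is
$$q(\Gamma)=e^{-2\beta|\Gamma|}\,\mathsf P_G(\omega\cap\Delta=\emptyset),\tag{A1}$$
and, given $\Gamma$, the remaining contours have law $\mathsf P_{G\setminus\Delta}$ [17]. We use two standard facts.

**(F1) Locality.** The configuration $\omega$ is a uniform even subgraph of the random-cluster representation of the dual Ising model [18]. That model is subcritical, and its connectivities decay exponentially even with wired boundary conditions [19]. Exploring the boundary cluster in the dominating wired measure gives the following statements for an edge set $U$, each with error $C|U|e^{-c\ell}$:

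- If two graphs coincide within distance $\ell$ of $U$, their configurations can be coupled to agree on $U$.
- The configuration on $U$ is independent of that beyond distance $\ell$.
- No contour meeting $U$ has diameter greater than $\ell$.

Deleting the edges of $\Delta$ one at a time writes the last factor of Eq. (A1) as a product of single-edge probabilities. Each lies in $[1/2,1]$, and depends on the graph beyond distance $\ell$ by $O(e^{-c\ell})$.

**(F2) Skeleton bound.** Cut a family of contours into arcs of diameter at most $L/4$, at prescribed vertices. The total weight of such families is at most $\prod Ce^{-\kappa|z|}$. The product runs over the arcs, and $|z|$ is the Euclidean length of the displacement of an arc.

This is the random-line inequality of Pfister and Velenik [17], also summarized in Sec. 2 of Ref. [11]. One sums over one arc at a time. Restricting the graph to a planar box around the arc increases its weight, and Griffiths' inequality bounds the sum by the dual two-point function in the plane. The latter is at most $e^{-\tau(z)}$, where [20]
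$$\tau(z)=\max\{p\cdot z:\cosh p_1+\cosh p_2\le1+\cosh\kappa\}.$$
Finally $\tau(z)\ge\kappa|z|$, because $\cosh p_1+\cosh p_2\le1+\cosh|p|$.

Fix a small $\delta$. Call a contour *long* if its lift to the plane has diameter greater than $\delta L$. Its *skeleton* is the polygon obtained by successive first exits from discs of radius $\delta L/3$. There are at most $(CL^2)^n$ families of skeletons with $n$ vertices, and their total length is at least $n\delta L/6$. By (F2), for $y\le3L$,
$$\sum_{\Gamma:\ \text{skeleton length}\ \ge y}q(\Gamma)\le L^Ce^{-\kappa y}.\tag{A2}$$
The bound persists if a bounded number of vertices is added to the skeletons.

Define the *excess* of a horizontal contour as the maximum of $|z|+|(L,0)-z|-L$ over the displacements $z$ of its arcs. By Eq. (A2), horizontal contours with excess at least $y\le L$ have total weight at most $L^Ce^{-\kappa(L+y)}$. Pairs of horizontal contours, one of which has such an excess, have total weight at most $L^Ce^{-\kappa(2L+y)}$. An irregular contour has excess at least $L^{1/3}$.

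The total weight $Q$ of horizontal contours satisfies
$$Q=e^{-\kappa L+O(\ln L)}.\tag{A3}$$
The upper bound follows from Eq. (A2). For the lower bound, choose eight roughly equally spaced points on a dual row. The two-point function of consecutive points is at least $L^{-C}e^{-\kappa L/8}$ [20]. Random lines that leave a box of side $L/2$ centered between them contribute exponentially less, so the bound also holds in that box with free boundary conditions.

By the FKG inequality, the random-cluster configuration then contains a winding cycle with probability at least $L^{-C}e^{-\kappa L}$. Given such a cycle, $\omega$ has nontrivial homology with probability at least $1/2$. By Eq. (A2), winding contours that are neither horizontal nor vertical have exponentially smaller weight. This proves Eq. (A3).

*Proof of Lemma 1.* Part (a) follows from (F1) and App. B.

Put $Z=Q^2/2$. By Eqs. (A2) and (A3), irregular interfaces have negligible relative weight. For two regular interfaces at macroscopic distance, (F1) shows that $q(\gamma_a,\gamma_b)=q(\gamma_a)q(\gamma_b)$ with negligible relative error. The total weight at each height is $Q/L$.

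Given the two interfaces, (F1) shows that all other contours are small, except with negligible probability. It also gives the independence and the local laws stated in (b). Appendix B then shows that the required sites are settled. This proves (b) and (c).

For (d), erase all contours that are not long, by reversing the spins inside them. Let $\alpha$ be the fraction of plus spins that results, and let $\chi$ be the indicator of $\alpha>1/2$. A flip involves a bounded number of contours, so it changes $\alpha$ by $O(\delta^2)$. We thus need only consider $\alpha=1/2+O(\delta^2)$. By Eq. (A2), we may also assume that the total skeleton length is at most $(2+\delta^2)L$.

Suppose that no contour winds. By the isoperimetric inequality, the long contours then enclose an area fraction of at most $(2+\delta^2)^2/4\pi+O(\delta)<0.4$. This contradicts the value of $\alpha$.

Otherwise the length bound leaves exactly two long contours. Both wind along the same axis, with transverse extent $O(\delta L)$, and their distance is $L/2+O(\delta L)$. Part (c) now gives (d). ∎

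## Appendix B: Relaxation within a phase

We use Corollary 2 of Lubetzky, Martinelli, Sly and Toninelli [11]. For every $\beta>\beta_c$, the inverse gap in a square of side $\ell$ with plus boundary conditions is at most $\ell^{C\ln\ell}$. The polynomial bound of Ganguly and Gheissari [12] is stronger, but is not needed here. Our field changes the Gibbs weights and the rates by bounded factors, so the estimate also holds in its presence.

Take $\ell=\exp[(\ln L)^{1/3}]$, and consider the square of side $\ell$ around $i$, with plus boundary conditions. At time $t_0$, the distance from equilibrium is at most $\exp(C\ell^2-t_0\ell^{-C\ln\ell})$, which is less than $e^{-\ell}$ for large $L$.

Let $\mu_h^+$ be the infinite-volume plus phase, reweighted by the field restricted to $\Lambda_i$. Its density with respect to the zero-field plus phase is bounded above and below. By (F1), with probability $1-Ce^{-c\ell}$ the small square contains a circuit of plus spins around $i$, diagonal steps being allowed. Conditioning on the outermost such circuit and using the FKG inequality, we find that the equilibrium magnetization at $i$ in the square exceeds that of $\mu_h^+$ by at most $Ce^{-c\ell}$.

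The infinite-volume process started from all plus lies below the process in the square, and above the stationary process with law $\mu_h^+$. It therefore agrees with the stationary process at site $i$ and time $t_0$, except with probability $Ce^{-c\ell}$. Freezing the exterior of $\Lambda_i$ adds an error $Ce^{-R}$.

Choose $\epsilon_L=e^{-\sqrt\ell}$. By Markov's inequality, site $i$ fails to be $+$settled with probability at most $Ce^{-c\ell+\sqrt\ell}$. Both this probability and $\epsilon_L$ are negligible. The minus phase is treated in the same way.

## Appendix C: Mobility of an interface

We prove Lemma 2 by a canonical-path argument [21], raising the upper interface one column at a time. Here we set $\ell=(\ln L)^2$.

Sample the interfaces $(\gamma_a,\gamma_b)$ from $\pi_{a,b}$. By Eqs. (A2) and (A3), the excess of $\gamma_b$ is at most $\ell$, except with probability $O(L^{-10})$. We condition on this event. The part of $\gamma_b$ within horizontal distance $\ell$ of any column then lies in a box of side $C\ell$.

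Take the spin configuration whose only contours are $\gamma_a$ and $\gamma_b$. For $0\le j\le L$, shift up by one row its spins near height $Lb$ in the columns $1,\dots,j$. Let $\Gamma_j$ be the resulting family of contours. It has four properties:

- $\Gamma_0$ is the original pair, and $\Gamma_L$ is the pair with $\gamma_b$ raised by one row.
- $\Gamma_j$ and $\Gamma_{j+1}$ differ only in a box of side $C\ell$.
- Outside two such boxes, one at each seam, $\Gamma_j$ is locally a translate of $\Gamma_0$. The product formula in (F1) therefore gives $q(\Gamma_j)\ge e^{-C\ell^2}q(\Gamma_0)$.
- For each $j$, the family $\Gamma_j$ determines $\Gamma_0$. All its contours other than $\gamma_a$ meet a seam box. Hence a given configuration contains at most $e^{C\ell^2}$ of the possible families $\Gamma_j$.

Let $\pi_j$ be the law obtained by first sampling the interfaces, and then sampling $\mu$ conditioned to contain $\Gamma_j$, with the plus phase above $\gamma_a$. The last two properties give
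$$\pi_j\le e^{C\ell^2}\mu/Z .$$
By Lemma 1(b), $\pi_0$ and $\pi_L$ are within $O(L^{-10})$ of $\pi_{a,b}$ and $\pi_{a,b+1/L}$ in total variation.

By (F1), we can couple $\pi_j$ and $\pi_{j+1}$ so that the two configurations agree outside a box of side $C\ell$, except with probability $L^Ce^{-c\ell}$. We join them by flipping the differing spins in a fixed order, which takes at most $C\ell^2$ steps. Each flip changes $\mu$ by a bounded factor. The law of every intermediate configuration is thus at most $e^{C\ell^2}\mu/Z$, with a larger $C$.

By Lemma 1(c), all intermediate configurations are strips with positions within $o(1)$ of $(a,b)$, except with negligible probability. By the Cauchy–Schwarz inequality, each step changes the mean of $f$ by at most
$$e^{C\ell^2}\sqrt{\mathcal E'(f)/Z}.$$
Summing over the $O(L\ell^2)$ steps and adding the failure probabilities proves Lemma 2. ∎

## References

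[1] V. Privman and M. E. Fisher, J. Stat. Phys. **33**, 385 (1983).

[2] C. Borgs and R. Kotecký, J. Stat. Phys. **61**, 79 (1990).

[3] A. Pelissetto and E. Vicari, Phys. Rev. E **96**, 012125 (2017); arXiv:1705.03198.

[4] H. Panagopoulos, A. Pelissetto and E. Vicari, Phys. Rev. D **98**, 074507 (2018).

[5] P. Fontana, arXiv:1903.01513.

[6] A. Pelissetto and E. Vicari, arXiv:2507.21286.

[7] K. Brendel, G. T. Barkema and H. van Beijeren, Phys. Rev. E **67**, 026119 (2003).

[8] S. Kim and I. Seo, arXiv:2109.13583 and arXiv:2212.13746.

[9] F. Martinelli, J. Stat. Phys. **76**, 1179 (1994); F. Cesi, G. Guadagni, F. Martinelli and R. H. Schonmann, J. Stat. Phys. **85**, 55 (1996).

[10] E. Marcelli and F. Martinelli, J. Stat. Phys. **84**, 655 (1996); R. Gheissari and A. Sinclair, Ann. Appl. Probab. **33**, 3916 (2023).

[11] E. Lubetzky, F. Martinelli, A. Sly and F. L. Toninelli, J. Eur. Math. Soc. **15**, 339 (2013); arXiv:1012.1271.

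[12] S. Ganguly and R. Gheissari, arXiv:2611.31180.

[13] J. B. Keller, J. Math. Phys. **5**, 548 (1964); A. M. Dykhne, Sov. Phys. JETP **32**, 63 (1971).

[14] T. M. Liggett, *Interacting Particle Systems* (Springer, 1985).

[15] C. Kipnis and S. R. S. Varadhan, Commun. Math. Phys. **104**, 1 (1986). For interface mobility, see H. Spohn, J. Stat. Phys. **71**, 1081 (1993).

[16] Ş. Nacu, Probab. Theory Relat. Fields **127**, 177 (2003).

[17] C.-E. Pfister and Y. Velenik, Probab. Theory Relat. Fields **109**, 435 (1997); Commun. Math. Phys. **204**, 269 (1999).

[18] G. Grimmett and S. Janson, Electron. J. Combin. **16**, R46 (2009).

[19] H. Duminil-Copin, A. Raoufi and V. Tassion, Ann. Math. **189**, 75 (2019).

[20] B. M. McCoy and T. T. Wu, *The Two-Dimensional Ising Model* (Harvard University Press, 1973).

[21] M. Jerrum and A. Sinclair, SIAM J. Comput. **18**, 1149 (1989).
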